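\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\bd}{\partial}
\newcommand{\hf}{[\tfrac12]}
\newcommand{\Witt}{\mathrm{Witt}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title{Steenrod's problem for cycles with complex algebraic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the integral homology classes that can be represented by pseudomanifolds whose singularities are locally those of complex algebraic varieties. They are exactly the classes represented by Witt spaces, or equivalently those that lift to connective $K$-homology away from $2$. Products of two explicit isolated singularities suffice as local models. As a consequence, there is a compact oriented polyhedron that is locally homeomorphic to complex varieties but receives no map of degree one from a closed topological manifold.
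\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Th54}, Thom answered Steenrod's question \cite{Ei49} of whether every integral homology class is carried by a closed oriented manifold. The answer is no, so some classes force every representing cycle to be singular. Sullivan \cite{Su71a} and Baas \cite{Ba73} later showed how to represent such classes using joins of cones on bordism generators, the first of these being the cone on $\CP^2$. Singularities of that kind do not occur in complex geometry. Indeed, Sullivan \cite{Su71b} showed that the link of a point of a complex variety has vanishing Euler characteristic.

This leaves open how much of homology can be represented using the singularities that \emph{do} occur in complex geometry. If the whole cycle is a compact complex variety, then Hironaka's theorem \cite{Hi64} replaces it by a manifold, and nothing is gained. The question has content when the condition is imposed locally. Call a pseudomanifold \emph{locally algebraic} if it is locally piecewise linearly (PL) homeomorphic to products of Euclidean spaces with complex varieties. Which homology classes are represented by locally algebraic pseudomanifolds?

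The question arises directly from the works just cited, although we do not know a place where it is posed in exactly these words. As far as we know, only two bounds were available. The lower bound is that manifolds are locally algebraic. The upper bound comes from intersection homology. Locally algebraic spaces have only strata of even codimension, so they satisfy the duality theorem of Goresky and MacPherson \cite{GM80} and are Witt spaces in the sense of Siegel \cite{Si83}. Their fundamental classes therefore lift to $ko\hf$.

We will show that the upper bound is the answer, in all dimensions and with integer coefficients. The main step is to fill in generators of the oriented bordism ring by locally algebraic spaces. If arbitrary links of odd dimension were allowed, this would follow from Neumann's theorem that a manifold of signature zero is bordant to a mapping torus \cite{Ne71}. That theorem gives no control of the fiber, whereas we need the fiber to be the link of a complex singularity. We will get all the generators from just two fibers, of dimensions $5$ and $9$.

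Several ingredients are borrowed. The description of $ko\hf$ by killing generators of signature zero is due to Sullivan. The use of $\HP^2$-bundles as bordism generators goes back to Kreck and Stolz \cite{KS93}. Our computation of characteristic numbers is of the same kind as theirs and as Totaro's for flops \cite{To00}. What we add is a surgery, performed in families, that turns certain of these bundles into bundles of algebraic links, together with the fact that these special bundles already generate.

\paragraph{Outline of results.}
Section \ref{S: background} fixes definitions and states the results on bordism that we quote. In Section \ref{S: links} we identify the links of two isolated singularities. The first, $C_3$, is the affine cone over a rational surface. The second, $C_5$, is the affine cone over the quintic del Pezzo fourfold. Section \ref{S: bordisms} contains the surgery, and Section \ref{S: groups} applies it to the bordism ring.

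\begin{theorem*}[Theorem \ref{T: bound}]
A closed oriented smooth manifold $M$ has signature zero if and only if, for some $a\geq 0$, the union of $2^a$ copies of $M$ bounds a compact oriented locally algebraic pseudomanifold.
\end{theorem*}

In Section \ref{S: homology} we pass to homology theories and obtain the main result.

\begin{theorem*}[Theorem \ref{T: main}]
Let $Y$ be a CW complex and let $\xi\in H_n(Y;\Z)$. The following are equivalent:
\begin{enumerate}
\item $\xi$ is represented by a pseudomanifold locally modeled on the spaces $\R^j\times (C_3)^a\times (C_5)^b$,
\item $\xi$ is represented by a locally algebraic pseudomanifold,
\item $\xi$ is represented by a pseudomanifold with only strata of even codimension,
\item $\xi$ is represented by a Witt space,
\item the image of $\xi$ in $H_n(Y;\Z\hf)$ lifts to $ko_n(Y)\hf$.
\end{enumerate}
\end{theorem*}

Section \ref{S: resolution} deduces that resolution of singularities has no counterpart for locally algebraic spaces, even in a very weak topological form.

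\begin{theorem*}[Theorem \ref{T: no resolution}]
There is a closed oriented pseudomanifold $X$, locally PL homeomorphic to complex algebraic varieties, such that no closed oriented topological manifold maps to $X$ with degree prime to $3$.
\end{theorem*}

Some remaining questions are listed in Section \ref{S: Q}.

\section{Background definitions and quoted results}\label{S: background}

Pseudomanifolds are PL, have no strata of codimension one, and have collared boundaries. Witt spaces are taken with rational coefficients. Smooth manifolds and complex varieties carry their usual PL structures. A closed oriented pseudomanifold $X$ \emph{represents} $\xi\in H_n(Y;\Z)$ if $f_*[X]=\xi$ for some map $f:X\to Y$.

\paragraph{Locally algebraic spaces.}

\begin{definition}
A pseudomanifold is \emph{locally algebraic} if each interior point has a neighborhood that is PL homeomorphic to an open subset of $\R^j\times V$, for some $j\geq0$ and some complex algebraic variety $V$ of pure dimension, and if the same holds for its boundary. We write $\Omega_n^{\alg}(Y)$ for the oriented bordism group of maps from closed locally algebraic $n$-dimensional pseudomanifolds to $Y$.
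\end{definition}

No compatibility between the local models is assumed. In particular, their stratifications need not agree on overlaps. This is remedied by the intrinsic stratification.

\begin{lemma}\label{L: even}
A locally algebraic pseudomanifold has a stratification with only strata of even codimension. In particular, it is a Witt space.
\end{lemma}

\begin{proof}
Because of the collar, it suffices to treat the interior. The intrinsic stratification of a PL pseudomanifold is a pseudomanifold stratification, is determined locally, and coarsens all other stratifications \cite[Section 2]{Fr15}. Each model $\R^j\times V$ has a stratification with only strata of even codimension. Locally, an intrinsic stratum is a finite union of these, so it has the dimension of one of them. The Witt condition concerns only strata of odd codimension.
\end{proof}

\paragraph{Smooth bordism.}
For a closed oriented smooth manifold $M^{4k}$, let $s_k(M)$ be the characteristic number given by the sum of the $2k$-th powers of the Pontryagin roots. Let $m_k=p$ if $2k+1$ is a power of a prime $p$, and let $m_k=1$ otherwise. We use two classical facts.

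\begin{enumerate}
\item[(A)] (Milnor, Novikov; see \cite{St68}.) The number $s_k(M)$ is divisible by $m_k$. If $M_k^{4k}$, $k\geq1$, are manifolds such that the odd part of $s_k(M_k)$ is $\pm m_k$, then $\Omega_*^{SO}\hf=\Z\hf[M_1,M_2,\dots]$.
\item[(B)] (Thom; see \cite[Section 15]{CF64}.) Every integral homology class has an odd multiple that is represented by a smooth manifold.
\end{enumerate}

\paragraph{Witt bordism.}
The next fact is due to Siegel \cite{Si83}. By \cite{Fr15}, it makes no difference whether Witt spaces and their bordisms are equipped with stratifications.

\begin{enumerate}
\item[(C)] Witt bordism $\Omega_*^{\Witt}(\cdot)$ is a homology theory. The group $\Omega_n^{\Witt}(pt)\hf$ vanishes unless $n=4i\geq0$, in which case the signature maps it isomorphically to $\Z\hf$. There is an isomorphism of homology theories $\Omega_*^{\Witt}(\cdot)\hf\cong ko_*(\cdot)\hf$.
\end{enumerate}

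Since $H^0(ko;\Z\hf)\cong\Z\hf$, this isomorphism carries the fundamental class transformation to a unit multiple of the standard map $ko_*(\cdot)\hf\to H_*(\cdot\,;\Z\hf)$.

\paragraph{Bordism with singularities.}
Let $\Sigma=(P_2,P_3,\dots)$ be a sequence of closed oriented smooth manifolds with $\dim P_k=4k$. A \emph{$\Sigma$-manifold} is a compact oriented smooth manifold with corners $M$ whose boundary is divided into faces $\bd_0M,\bd_2M,\bd_3M,\dots$, together with compatible identifications
\[
\bigcap_{k\in\omega}\bd_kM\cong M(\omega)\times\prod_{k\in\omega}P_k
\]
for the finite sets $\omega\subset\{2,3,\dots\}$. Here $M(\emptyset)=M$. A map from $M$ to a pair $(Y,Y_0)$ is required to take $\bd_0M$ to $Y_0$ and, on each of these intersections, to factor through $M(\omega)$. The face $\bd_0M$ plays the role of the boundary.

\begin{enumerate}
\item[(D)] (Baas \cite{Ba73}.) Bordism of $\Sigma$-manifolds is a homology theory $\Omega_*^\Sigma(\cdot)$. If the $[P_k]$ form a regular sequence in $\Omega_*^{SO}\hf$, then the natural map induces an isomorphism $\Omega_*^{SO}\hf/(P_2,P_3,\dots)\cong\Omega_*^\Sigma(pt)\hf$.
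\end{enumerate}

\section{Two algebraic links}\label{S: links}

Let $X$ be a closed connected smooth manifold, and let $X^\circ$ be the complement of an open disk. We put
\[
F(X)=\bd(X^\circ\times D^2).
\]
This is the result of surgery on a circle $\{x_0\}\times S^1$ in $X\times S^1$. We will show that $F(\CP^2\#\CP^2)$ and $F(\HP^2)$ are links of isolated complex singularities. We use the following cases of two classification theorems.

\begin{enumerate}
\item[(E)] (Barden \cite{Bar65}.) Two closed simply connected smooth $5$-manifolds with $w_2\neq0$ and with $H_2$ free of the same rank are diffeomorphic.
\item[(F)] (Wall \cite{Wa67}.) A closed $3$-connected smooth $9$-manifold $L$ with $H_4(L)$ free is determined, up to connected sum with a homotopy sphere, by $H_4(L)$ and the homomorphism $H_4(L)\to\pi_3(SO)=\Z$ given by $p_1/2$. In particular, these data determine $L$ up to PL homeomorphism.
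\end{enumerate}

Recall that the affine cone over a smooth projective variety is the open cone on the circle bundle of $\mathcal O(-1)$. The stable tangent bundle of this circle bundle is pulled back from the variety.

Let $S$ be $\CP^2$ blown up at two points, embedded by the very ample class $\ell=4H-E_1-E_2$. Let $C_3$ be the affine cone over $S$.

\begin{lemma}\label{L: five}
The link of $C_3$ is diffeomorphic to $F(\CP^2\#\CP^2)$.
\end{lemma}

\begin{proof}
The class $\ell$ is primitive. By the homotopy sequence of the circle bundle, the link is simply connected and has $H_2=\ker(\ell:H_2(S)\to\Z)\cong\Z^2$. The class $w_2(S)=H+E_1+E_2$ is neither $0$ nor $\ell$ modulo $2$, so its pullback to the link is non-zero.

Now let $X=\CP^2\#\CP^2$. The $6$-manifold $X^\circ\times D^2$ has handles of index at most $2$, so the inclusion of its boundary is $3$-connected. Thus $F(X)$ is also simply connected, with $H_2\cong\Z^2$ and $w_2\neq0$. Apply (E).
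\end{proof}

Next, let $G$ be the Grassmannian of $2$-planes in $\C^5$, with its Pl\"ucker embedding, and let
\[
V=\{p_{13}+p_{24}=0,\ \ p_{14}+p_{25}=0\}\subset G.
\]
Thus $V$ consists of the planes that are isotropic for a pencil of $2$-forms, and every non-zero member of this pencil has rank $4$. If the two equations failed to be transverse at a plane, that plane would lie in the kernel of a non-zero member, which is impossible. So $V$ is a smooth fourfold. Let $C_5$ be the affine cone over $V$.

\begin{lemma}\label{L: nine}
The link of $C_5$ is PL homeomorphic to $F(\HP^2)$.
\end{lemma}

\begin{proof}
The circle acting on $\C^5$ with weights $(1,0,2,3,4)$ preserves $V$. Its fixed points on $V$ are the six coordinate planes other than $13$, $24$, $14$ and $25$, so $\chi(V)=6$. By the Lefschetz hyperplane theorem, $V$ is simply connected, and $H^i(G)\to H^i(V)$ is bijective for $i<4$ and injective with torsion-free cokernel for $i=4$. Poincar\'e duality now gives $b_4(V)=2$, so the map is bijective for $i=4$ as well, and $H^*(V)$ is free and concentrated in even degrees. If $U$ is the tautological bundle and $h=c_1(U^*)$, then $H^2(V)$ has basis $h$, while $H^4(V)$ has basis $h^2,c_2(U)$.

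The link $L$ is the circle bundle with Euler class $-h$, so it is simply connected. The Gysin sequence shows that $H^2(L)=H^3(L)=0$, that $H^4(L)\cong\Z$ is generated by $c_2(U)$, and that $H^5(L)$ is free. Hence $L$ is $3$-connected and $H_4(L)\cong\Z$.

In complex $K$-theory we have $TV=5U^*-U^*\otimes U-2\,\mathcal O(1)$. Over $L$ the class $h$ vanishes, so we may write the Chern roots of $U$ as $\pm y$, with $c_2(U)=-y^2$. Summing squares of Chern roots gives
\[
p_1(L)=5\cdot 2y^2-2\,(2y)^2=-2c_2(U).
\]
Thus $p_1/2$ generates $H^4(L)$.

The manifold $F(\HP^2)$ is the boundary of a $D^6$-bundle over $S^4=\HP^1$. It too is $3$-connected with $H_4\cong\Z$, and $p_1/2$ is a generator because this is so for $\HP^2$. Apply (F).
\end{proof}

\section{Bordisms}\label{S: bordisms}

In this section we convert certain bundles with fiber $X$ into bundles with fiber $F(X)$ over a base of one lower dimension. We then cone off the fibers.

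\begin{definition}
Let $T$ be a torus. A smooth action of $T\times S^1$ on a closed connected oriented manifold $X$ is \emph{balanced} if it has a fixed point $x_0$ whose real tangent representation has the form
\[
W=W_0\oplus(\lambda\otimes\C^2),
\]
where $S^1$ acts trivially on $W_0$, $\lambda$ is a character of $T$, and $t\in S^1$ acts on $\C^2$ by $\mathrm{diag}(t^e,t^{-e})$ for some integer $e$.
\end{definition}

Suppose we are given a principal $T$-bundle $E\to B$ over a closed oriented smooth manifold. Its product with the Hopf bundle $S^3\to\CP^1$ is a principal $T\times S^1$-bundle. We denote the associated $X$-bundle over $B\times\CP^1$ by
\[
N(X,E)=(E\times S^3)\times_{T\times S^1}X.
\]

\begin{proposition}\label{P: surgery}
If the action is balanced, then $N(X,E)$ is oriented bordant to the total space of a smooth bundle over $B\times S^1$ with fiber $F(X)$.
\end{proposition}

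\begin{proof}
We have $N(X,E)=E\times_T R$, where $R=S^3\times_{S^1}X$. It is enough to find a $T$-equivariant oriented bordism from $R$ to the mapping torus of a $T$-equivariant diffeomorphism of $F(X)$. Applying $E\times_T(\cdot)$ to that bordism will then prove the proposition.

Circle bundles over closed oriented surfaces are classified up to bordism by their Euler numbers. The Hopf bundle is therefore bordant to the bundle over a suitably oriented $2$-torus that is obtained from the trivial bundle over $S^1\times[0,1]$ by the clutching function $t\mapsto t$. Passing to associated $X$-bundles gives a bordism from $R$ to the mapping torus of
\[
\phi:X\times S^1\to X\times S^1,\qquad \phi(x,t)=(t\cdot x,t).
\]
This bordism is $T$-equivariant because $T$ commutes with $S^1$.

Identify an invariant neighborhood of $x_0$ with $W$, and let $D(W)$ be the unit disk of an invariant metric. The trace of the surgery on $\{x_0\}\times S^1$ is
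\[
K=(X\times S^1\times[0,1])\ \cup_{D(W)\times S^1\times\{1\}}\ (D(W)\times D^2).
\]
It is an oriented $T$-bordism from $X\times S^1$ to $F(X)$.

The group $SU(2)$ acts on $W$ through the factor $\C^2$, and this action commutes with $T$. By hypothesis, $S^1$ acts on $W$ through the loop $t\mapsto\mathrm{diag}(t^e,t^{-e})$ in $SU(2)$. As $SU(2)$ is simply connected, this loop extends to a smooth map $g:D^2\to SU(2)$, which we take to be independent of the radius near $\bd D^2$. Define a diffeomorphism of $K$ by $\phi\times\mathrm{id}$ on the first piece and by
\[
(w,z)\mapsto(g(z)w,z)
\]
on the second. The two formulas agree where the pieces meet and are compatible with rounding the corner. The resulting diffeomorphism preserves orientation and commutes with $T$. Its mapping torus is an oriented $T$-bordism from the mapping torus of $\phi$ to a mapping torus with fiber $F(X)$.
\end{proof}

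\begin{lemma}\label{L: cone}
Let $\pi:N\to A$ be a smooth bundle of closed oriented manifolds with connected fiber $F$ of positive dimension. Then $N$ bounds a compact oriented pseudomanifold whose interior is locally PL homeomorphic to $\R^{\dim A}\times cF$, where $cF$ is the open cone.
\end{lemma}

\begin{proof}
Triangulate $\pi$ as a PL bundle \cite{Pu67}, and let $\bar cF$ be the closed cone. For a simplex $\sigma$, the product $\sigma\times\bar cF$ is a cone on $(\sigma\times F)\cup(\bd\sigma\times\bar cF)$. Working up through the simplices $\sigma$ of $A$, we attach a cone on the union of $\pi^{-1}(\sigma)$ with the pieces already attached over $\bd\sigma$. By the same induction, any trivialization of $\pi$ over a subcomplex $A'$ extends conewise to a PL homeomorphism from the part of the new space over $A'$ to $A'\times\bar cF$. Taking $A'$ to be the star of a vertex gives the local models. The complement of the cone points is a manifold that deformation retracts to its boundary $N$, so the orientation of $N$ extends.
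\end{proof}

Combining these results with Lemmas \ref{L: five} and \ref{L: nine}, we obtain the following.

\begin{corollary}\label{C: bounds}
Let $X$ be $\CP^2\#\CP^2$ or $\HP^2$, with a balanced action. Then $N(X,E)$ bounds a compact oriented pseudomanifold whose interior is locally modeled on $\R^j\times C_3$ or on $\R^j\times C_5$, respectively.
\end{corollary}

\section{Bordism groups}\label{S: groups}

We now show that Corollary \ref{C: bounds} supplies a generator of $\Omega_*^{SO}\hf$ in each dimension $4k\geq8$.

We identify characters of a torus with classes in the second cohomology of its classifying space, and we write $u$ for the standard character of the factor $S^1$. For a manifold $X$ with a torus action, let $S_k(X)$ be the integral over $X$ of the equivariant class $s_k(TX)$. This is a polynomial in the characters, and it is natural under homomorphisms of tori. If the fixed points are isolated, the localization formula \cite{AB84} gives
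\begin{equation}\label{E: loc}
S_k(X)=\sum_{\text{fixed points}}\frac{w_1^{2k}+\dots+w_d^{2k}}{w_1\cdots w_d},
\end{equation}
where the $w_i$ are the tangent weights, with signs compatible with the orientation.

The class $s_k$ is additive under Whitney sum. If $N(X,E)$ has dimension $4k$, the contribution of the tangent bundle of the base vanishes for dimensional reasons, and so
\begin{equation}\label{E: number}
s_k(N(X,E))=\pm\langle S_k(X),[B\times\CP^1]\rangle.
\end{equation}
If $B$ is a product of complex projective spaces and $E$ is the product of their Hopf bundles, the right side is, up to sign, a single coefficient of $S_k(X)$. Every coefficient of a monomial of degree one in $u$ arises this way.

\subsection{Dimension eight}

\begin{lemma}\label{L: eight}
There are a balanced action on $X=\CP^2\#\CP^2$ and a bundle $E$ such that $N(X,E)$ has dimension $8$ and $s_2(N(X,E))=\pm20$.
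\end{lemma}

\begin{proof}
Let $P(\alpha,\beta)$ be the projective plane of the representation with weights $0,\alpha,\beta$. Its three coordinate points have tangent weights $(\alpha,\beta)$, $(-\alpha,\beta-\alpha)$ and $(-\beta,\alpha-\beta)$. By \eqref{E: loc},
\[
S_2(P(\alpha,\beta))=\frac{\alpha^5-\beta^5-(\alpha-\beta)^5}{\alpha\beta(\alpha-\beta)}=5(\alpha^2-\alpha\beta+\beta^2).
\]
Let $T$ be a circle with character $x$, and put
\[
X_1=P(x+u,\,x-u),\qquad X_2=P(u-x,\,-2u).
\]
The third coordinate point of $X_1$ has weights $(u-x,2u)$, and the first coordinate point of $X_2$ has weights $(u-x,-2u)$. Conjugating the second coordinate gives an orientation-reversing isomorphism between these representations. So we can form the equivariant connected sum $X=X_1\#X_2$ at these points. The first coordinate point of $X_1$ survives, and its weights $(x+u,x-u)$ show that the action is balanced.

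Since $X$ is equivariantly bordant to $X_1\amalg X_2$,
\[
S_2(X)=5(x^2+3u^2)+5(x^2-4xu+7u^2).
\]
The coefficient of $xu$ is $-20$. Take $B=\CP^1$ in \eqref{E: number}.
\end{proof}

\subsection{Higher dimensions}

\begin{lemma}\label{L: high}
Let $n=2k\geq6$, and let $i$ be odd with $3\leq i\leq n-3$. There are a balanced action on $\HP^2$ and a bundle $E$ such that $N(\HP^2,E)$ has dimension $4k$ and
\[
s_k(N(\HP^2,E))=\pm2^{\,i-1}\left(\binom ni-n\right).
\]
\end{lemma}

\begin{proof}
Let $a,b,c$ be the standard characters of the maximal torus of $Sp(3)$. At the first coordinate point of $\HP^2$ the weights are $a\pm b$ and $a\pm c$. The weights at the other two points are obtained by cyclic permutation. Put
\[
f(a,b)=(a+b)^{n+1}(a-b)+(a-b)^{n+1}(a+b).
\]
Writing \eqref{E: loc} over a common denominator gives
\begin{equation}\label{E: HP}
S_k(\HP^2)=-\frac{f(a,b)+f(b,c)+f(c,a)}{(a^2-b^2)(a^2-c^2)(b^2-c^2)}.
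\end{equation}

Let $T$ be a $2$-torus with characters $x,y$, and let $T\times S^1$ act by
\[
a=x+u,\qquad b=x-y-u,\qquad c=x+y-u.
\]
Up to sign, the weights at the first coordinate point are
\[
a+b=2x-y,\quad a+c=2x+y,\quad a-b=y+2u,\quad c-a=y-2u.
\]
So the action is balanced, with $\lambda=y$ and $e=2$. We also have $b+c=2x-2u$ and $b-c=-2y$.

By homogeneity we may set $y=1$. Write $z=2x$ and $\epsilon=2u$, and work modulo $\epsilon^2$. The denominator in \eqref{E: HP} becomes $2(z^2-1)(z-\epsilon)$. The numerator becomes $\Phi_0+\epsilon\Phi_1$, where
\begin{align*}
\Phi_0&=(z-1)^{n+1}+(z+1)^{n+1}+2z-2z^{n+1}-2^{n+1}z,\\
\Phi_1&=(z-1)^{n+1}-(z+1)^{n+1}-2(n+1)+2(n+1)z^{n}+2^{n+1}.
\end{align*}
Since $n$ is even,
\begin{align*}
z\Phi_1+\Phi_0&=(z^2-1)\big((z-1)^n-(z+1)^n\big)+2nz(z^n-1)\\
&=-2(z^2-1)\sum_{\substack{1\leq j\leq n-1\\ j\text{ odd}}}\left(\binom nj-n\right)z^j.
\end{align*}
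The terms with $j=1$ and $j=n-1$ vanish. The coefficient of $u$ in \eqref{E: HP} is $-(z\Phi_1+\Phi_0)/\big(z^2(z^2-1)\big)$. Restoring $x$ and $y$, this is
\[
\sum_{\substack{3\leq j\leq n-3\\ j\text{ odd}}}2^{\,j-1}\left(\binom nj-n\right)x^{j-2}y^{n-3-j}.
\]
Take $B=\CP^{i-2}\times\CP^{n-3-i}$ in \eqref{E: number}. The total space then has dimension $2(n-5)+2+8=4k$.
\end{proof}

\begin{lemma}\label{L: gcd}
Let $n=2k\geq6$, and let $d$ be the greatest common divisor of the numbers $\binom ni-n$ for odd $i$ with $1\leq i\leq n-1$. Then the odd part of $d$ divides $m_k$.
\end{lemma}

\begin{proof}
Let $p$ be an odd prime dividing $d$, so that $\binom ni\equiv n\pmod p$ for all odd $i<n$.

First, $p$ does not divide $n$. Otherwise, let $i$ be the largest power of $p$ dividing $n$. Then $i$ is odd and less than $n$, and $\binom ni\not\equiv0\pmod p$ by Lucas's theorem, a contradiction.

Next, we use the identity
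\[
(i+1)(i+2)\binom n{i+2}=(n-i)(n-i-1)\binom ni.
\]
For $i=1$ and $i=3$, both binomial coefficients are congruent to the unit $n$. Hence $p$ divides
\[
(n-i)(n-i-1)-(i+1)(i+2)=(n+1)(n-2i-2).
\]
As $p$ cannot divide both $n-4$ and $n-8$, it divides $n+1$.

Write $n+1=p^jh$ with $p\nmid h$. If $h>1$, then $p^j<n$, and Lucas's theorem gives $\binom n{p^j}\equiv h-1$. But $n\equiv-1$, so $p$ divides $h$, a contradiction. Thus $n+1=p^j$ and $m_k=p$.

It remains to show that $p^2\nmid d$. If $j=1$, then $p\geq7$, and
\[
\binom n3-n=\frac{p(p-1)(p-5)}6
\]
is not divisible by $p^2$. If $j\geq2$, put $i=p^{j-1}$. Then $d$ divides
\[
\binom ni-\binom n{i-2}=\binom{p^j}{i}-\binom{p^j}{i-1}.
\]
The two terms on the right have $p$-adic valuations $1$ and $j$, so their difference has valuation $1$.
\end{proof}

\subsection{The kernel of the signature}

\begin{proposition}\label{P: generators}
There are closed oriented smooth manifolds $P_k^{4k}$, $k\geq2$, such that
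\[
\Omega_*^{SO}\hf=\Z\hf[\CP^2,P_2,P_3,\dots]
\]
and such that $P_k=\bd Z_k$ for a compact oriented pseudomanifold $Z_k$. The interior of $Z_2$ is locally modeled on $\R^3\times C_3$. For $k\geq3$, the interior of $Z_k$ is locally modeled on $\R^{4k-9}\times C_5$.
\end{proposition}

\begin{proof}
We have $s_1(\CP^2)=3=m_1$. Let $P_2$ be the manifold of Lemma \ref{L: eight}, noting that $m_2=5$. For $k\geq3$, Lemmas \ref{L: high} and \ref{L: gcd} provide an integer combination $P_k$ of manifolds $N(\HP^2,E)$ such that the odd part of $s_k(P_k)$ divides $m_k$. By (A), it equals $\pm m_k$, and we have polynomial generators. Corollary \ref{C: bounds} provides the $Z_k$.
\end{proof}

\begin{theorem}\label{T: bound}
A closed oriented smooth manifold $M$ has signature zero if and only if, for some $a\geq 0$, the union of $2^a$ copies of $M$ bounds a compact oriented locally algebraic pseudomanifold.
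\end{theorem}

\begin{proof}
By Lemma \ref{L: even} and (C), such a boundary has signature zero. In particular, every $P_k$ has signature zero. Since $\CP^2$ has signature one, the kernel of the signature in each degree of $\Omega_*^{SO}\hf$ lies in the ideal $(P_2,P_3,\dots)$. So if $M$ has signature zero, some $2^aM$ is smoothly bordant to a union of products $A_k\times P_k$ with $A_k$ closed and smooth. These bound the spaces $A_k\times Z_k$.
\end{proof}

\section{Bordism homology theories}\label{S: homology}

Let $\Sigma=(P_2,P_3,\dots)$ be the sequence of Proposition \ref{P: generators}. A $\Sigma$-manifold is usually made into a cycle by coning off the $P_k$. We fill them in with the $Z_k$ instead. This works because a product of complex varieties is again a complex variety.

For a $\Sigma$-manifold $M$, triangulated compatibly with its product structures, put
\[
\Theta(M)=\bigcup_\omega\ M(\omega)\times\prod_{k\in\omega}Z_k.
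\]
For $l\notin\omega$, the pieces indexed by $\omega$ and $\omega\cup\{l\}$ are glued along their common face
\[
M(\omega\cup\{l\})\times P_l\times\prod_{k\in\omega}Z_k.
\]
Only finitely many pieces are non-empty. A map from the $\Sigma$-manifold $M$ to $Y$ extends over $\Theta(M)$ by projecting each piece to $M(\omega)$.

\begin{lemma}\label{L: theta}
The space $\Theta(M)$ is a compact oriented pseudomanifold with boundary $\Theta(\bd_0M)$. Its interior is locally modeled on the spaces $\R^j\times(C_3)^a\times(C_5)^b$.
\end{lemma}

\begin{proof}
Let $Z_k'$ be the manifold part of $Z_k$, which contains a collar of $P_k$. Suppose first that we use $Z_k'$ in place of $Z_k$. We can perform the gluing one index at a time. Each step attaches a product with $Z_k'$ along an entire face, and the remaining faces retain their product structures. So the result is an oriented manifold, and its boundary comes from $\bd_0M$. This manifold is open and dense in $\Theta(M)$.

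Now take any point of $\Theta(M)$, and let $\tau$ be the set of $k$ for which it has a coordinate in $Z_k-Z_k'$. Only pieces with $\omega\supset\tau$ come near this point. Their union is the product of $\prod_{k\in\tau}Z_k$ with the space obtained from $M(\tau)$ by filling in the $P_l$ for $l\notin\tau$. By the first paragraph, applied to $M(\tau)$, the latter space is a manifold near the point in question. Proposition \ref{P: generators} now gives the local models. Finally, a collar of $\bd_0M$ that respects the product structures induces a collar of $\Theta(\bd_0M)$.
\end{proof}

\begin{proposition}\label{P: split}
For every CW complex $Y$, the composite
\[
\Omega_*^\Sigma(Y)\xrightarrow{\ \Theta\ }\Omega_*^{\alg}(Y)\longrightarrow\Omega_*^{\Witt}(Y)
\]
becomes an isomorphism after inverting $2$. In particular, $ko_*(Y)\hf$ is a natural direct summand of $\Omega_*^{\alg}(Y)\hf$.
\end{proposition}

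\begin{proof}
The construction $\Theta$ applies equally to relative cycles and to bordisms, and it commutes with taking boundaries. By Lemmas \ref{L: theta} and \ref{L: even}, it defines a transformation of homology theories $\Omega_*^\Sigma(\cdot)\to\Omega_*^{\Witt}(\cdot)$.

By (D) and Proposition \ref{P: generators}, the group $\Omega_*^\Sigma(pt)\hf$ is free over $\Z\hf$ on the powers of $\CP^2$. These manifolds are unchanged by $\Theta$ and have signature one. By (C), the transformation is an isomorphism on coefficients after inverting $2$. It is therefore an isomorphism for finite complexes. Since cycles and bordisms are compact, the same holds for all CW complexes.
\end{proof}

\begin{theorem}\label{T: main}
Let $Y$ be a CW complex and let $\xi\in H_n(Y;\Z)$. The following are equivalent:
\begin{enumerate}
\item $\xi$ is represented by a pseudomanifold locally modeled on the spaces $\R^j\times (C_3)^a\times (C_5)^b$,
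\item $\xi$ is represented by a locally algebraic pseudomanifold,
\item $\xi$ is represented by a pseudomanifold with only strata of even codimension,
\item $\xi$ is represented by a Witt space,
\item the image of $\xi$ in $H_n(Y;\Z\hf)$ lifts to $ko_n(Y)\hf$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each condition implies the next, by the definitions, Lemma \ref{L: even} and (C).

Assume (5). The classes satisfying (1) form a subgroup of $H_n(Y;\Z)$, since we can take disjoint unions and reverse orientations. By (C) and Proposition \ref{P: split}, there is an $r\geq 0$ such that $2^r\xi$ is represented by a space $\Theta(M)$ with $\bd_0M=\emptyset$. So $2^r\xi$ lies in this subgroup by Lemma \ref{L: theta}. By (B), an odd multiple of $\xi$ lies in it as well. Therefore $\xi$ does.
\end{proof}

\section{A locally algebraic space with no resolution}\label{S: resolution}

We now show that Theorem \ref{T: main} represents classes that no manifold can, even a topological one. We first compare topological and smooth characteristic numbers at the prime $3$. The comparison rests on Sullivan's analysis of $BSTOP$ and uses only standard methods, but we include the argument. Two more results are needed. Here $L$ denotes the Hirzebruch class.

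\begin{enumerate}
\item[(G)] (Sullivan; see \cite{MM79}.) Oriented topological bundles have natural Thom classes $\Delta$ in $KO\hf$ whose Pontryagin character is $L^{-1}$ times the ordinary Thom class. In particular, if $M$ is a closed oriented topological manifold and $\gamma\in K(M)$, then $\langle \mathrm{ch}(\gamma)L(M),[M]\rangle\in\Z\hf$. The map $BSO\to BSTOP$ is a rational equivalence.
\item[(H)] (Stong, Hattori; see \cite{St68}.) An element of $\Omega_n^{SO}\otimes\Q=H_n(BSO;\Q)$ lies in $\Omega_n^{SO}\otimes\Z_{(3)}$ if and only if its pairing with $\mathrm{ch}(\gamma)L$ lies in $\Z_{(3)}$ for every $\gamma\in K(BSO)$.
\end{enumerate}

\begin{lemma}\label{L: top}
Let $Y'$ be a finite complex with cells only in even dimensions, and let $f:M\to Y'$ be a map from a closed oriented topological $n$-manifold. The class of $f$ in $\Omega_n^{STOP}(Y')\otimes\Q=\Omega_n^{SO}(Y')\otimes\Q$ lies in $\Omega_n^{SO}(Y')\otimes\Z_{(3)}$.
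\end{lemma}

\begin{proof}
The normalized cannibalistic class $\psi^2\Delta/\Delta$ defines a map $\theta:BSTOP\to BSO_{(3)}$. Its Pontryagin character is $L/\psi^2L$, where $\psi^2$ multiplies by $4^j$ in degree $4j$. From the expansion of $\log(x/\tanh x)$, the restriction of $\theta$ to $BSO$ acts on $\pi_{4j}$, up to sign and a power of $2$, as multiplication by
\[
(4^j-1)(2^{2j-1}-1)B_{2j}/j.
\]
The $3$-adic valuation of $4^j-1$ is one more than that of $j$. The factor $2^{2j-1}-1$ is prime to $3$, and the Bernoulli number $B_{2j}$ has valuation $-1$ by the von Staudt--Clausen theorem. So the restriction is a $3$-local equivalence.

Composing $\theta$ with the inverse equivalence gives a map $BSTOP\to BSO_{(3)}$ that extends the localization of $BSO$. This map preserves rational Pontryagin classes. Hence $M$ carries a $3$-local stable vector bundle with the same rational Pontryagin classes as $M$. By (G), the class of $f$ in $H_n(BSO\times Y';\Q)$ therefore pairs into $\Z_{(3)}$ with $\mathrm{ch}(\gamma)L$ for every $\gamma\in K(BSO\times Y')$.

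Finally, $\pi_*MSO_{(3)}$ is concentrated in even degrees, so $MSO_{(3)}\wedge Y'_+$ is a wedge of even suspensions of $MSO_{(3)}$. Thus (H) holds with $BSO\times Y'$ in place of $BSO$, and the lemma follows.
\end{proof}

\begin{theorem}\label{T: no resolution}
There is a closed oriented pseudomanifold $X$, locally PL homeomorphic to complex algebraic varieties, such that no closed oriented topological manifold maps to $X$ with degree prime to $3$.
\end{theorem}

\begin{proof}
The Adams summand of $ku_{(3)}$ has mod $3$ cohomology $\mathcal A/\mathcal A(Q_0,Q_1)$, where $\mathcal A$ is the Steenrod algebra and the $Q_i$ are the Milnor operations \cite{Ad74}. Its minimal $17$-skeleton therefore has one cell of dimension $0$, further cells of dimensions $4,8,12,16$, and one cell of dimension $17$. The operation $Q_2$, of degree $17$, is non-zero on the bottom class. After clearing denominators, this skeleton is the $3$-localization of a finite spectrum $A$ with the same cells, and there is a map $A\to ku$ of degree prime to $3$ on the bottom cell.

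For a large even $n$, let $Y$ be a finite complex that is Spanier--Whitehead $n$-dual to $A$, with the dual cell structure. Then $Y$ contains a sphere $S^{n-17}$, and $Y'=Y/S^{n-17}$ has only even-dimensional cells. The map $A\to ku$ is an element of $\widetilde{ku}_n(Y)$. Its image $\xi\in H_n(Y)\cong H_n(Y')\cong\Z$ is prime to $3$. Applying realification shows that $\xi$ satisfies condition (5) of Theorem \ref{T: main}. So $\xi$ is represented by a pseudomanifold $X$ as in condition (1). As $n$ is even, the Euclidean factors in its local models are even-dimensional, and the models are complex varieties.

Suppose that $g:M\to X$ is a map from a closed oriented topological manifold with $g_*[M]=d[X]$ and $3\nmid d$. The composite $M\to Y$ determines a reduced class $\mu\in\widetilde\Omega_n^{SO}(Y)\otimes\Q$. By Lemma \ref{L: top}, its image $\mu'$ in $\widetilde\Omega_n^{SO}(Y')\otimes\Q$ is $3$-integral. Consider the exact sequence
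\[
\widetilde\Omega_n^{SO}(Y)_{(3)}\longrightarrow\widetilde\Omega_n^{SO}(Y')_{(3)}\xrightarrow{\ \bd\ }\widetilde\Omega_{n-1}^{SO}(S^{n-17})_{(3)}=(\Omega_{16}^{SO})_{(3)}.
\]
The last group is torsion-free, and $\bd\mu'$ vanishes rationally because $\mu'$ comes from $\mu$. Hence $\mu'$ lifts to $\widetilde\Omega_n^{SO}(Y)_{(3)}$, and the lift has homology class $d\xi$.

Dually, we obtain a map $A\to MSO_{(3)}$ that pulls the Thom class back to a generator of $H^0(A;\F_3)$. But $H^*(MSO;\F_3)$ is concentrated in even degrees, so $Q_2$ vanishes on the Thom class. This contradicts the choice of $A$.
\end{proof}

\section{Questions}\label{S: Q}

The prime $2$ disappears from Theorem \ref{T: main} because of (B), but it remains in Theorem \ref{T: bound}. We have not determined the kernel of $\Omega_*^{SO}\to\Omega_*^{\alg}(pt)$ at this prime. Does every closed oriented manifold of signature zero itself bound a locally algebraic space?

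Proposition \ref{P: split} identifies only a summand of $\Omega_*^{\alg}(Y)\hf$. It would be interesting to describe the complementary summand in terms of the links that occur.

Finally, our cycles use two isolated singularities and their products. Would the products of a single isolated singularity be enough? The ordinary double point of a threefold, whose link is $S^2\times S^3$, is a natural candidate.

\end{document}
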